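\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb}
\usepackage[headings]{fullpage}

\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newproof{pf}{Proof}

\begin{document}

\begin{frontmatter}
\title{Diophantine approximation by primes with algebraic coefficients:
the optimal exponent outside one number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

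\begin{abstract}
Let $s\ge3$ and $\eps>0$. Consider an indefinite linear form in $s$ variables
with real algebraic coefficients, any $s-1$ of which are linearly independent
over $\Q$. We prove that its values at primes come within
$(\max p_j)^{-(s-2)+\eps}$ of any given real number infinitely often, unless all
the ratios of its coefficients lie in a single number field, which depends only
on $s$ and $\eps$. The exponent $s-2$ is best possible. For three primes it
equals $1$, against the exponents $2/9$ of Matom\"aki and, on the Generalized
Riemann Hypothesis, $1/4$ of Baker and Harman for general real coefficients.
The proof combines the Subspace Theorem with a concatenation argument for box
norms.
\end{abstract}

\end{frontmatter}

\section{Introduction}

We ask how small $\eta$ can be in the inequality
\[
  \vert \lambda_1p_1^{k_1}+\cdots+\lambda_sp_s^{k_s}-\omega\vert\le\eta,
\]
if it is to have infinitely many solutions in primes.
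Gambini, Languasco \& Zaccagnini \cite{GLZ} treated the exponents $(1,1,k)$ with
$1<k\le3$. Their $\eta$ is a power of the largest term, with an exponent between
$-1/6$ and $0$. Exponents of this size are far from the expected truth, even in
the basic case $k_1=\cdots=k_s=1$, which is our subject.

The case of three linear terms goes back to A.~Baker \cite{Baker}. Suppose that
the $\lambda_j$ are non-zero and not all of the same sign, and that
$\lambda_1/\lambda_2$ is irrational. Then one may take
$\eta=(\max p_j)^{-\xi+\eps}$, with $\xi=1/10$ by Vaughan \cite{Vaughan},
$\xi=1/6$ by R.~C.~Baker \& Harman \cite{BH}, $\xi=1/5$ by Harman \cite{Harman}
and $\xi=2/9$ by Matom\"aki \cite{Matomaki}. The Generalized Riemann Hypothesis
gives $\xi=1/4$, see \cite{BH}. (A proof of that hypothesis was recently
announced, see \cite{Liu}; we do not use it.)
We reach $\xi=1$ for algebraic coefficients outside one number field, and we
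obtain the corresponding exponent for any number of primes.

Call $\lambda=(\lambda_1,\dots,\lambda_s)$ \emph{admissible} if its coordinates
are real algebraic numbers, not all of the same sign, and any $s-1$ of them are
linearly independent over $\Q$.

\begin{Theorem}
\label{main-thm}
For every $s\ge3$ and $\eps>0$ there is a real number field $K=K(s,\eps)$ with
the following property. Let $\lambda$ be admissible, assume that at least one
ratio $\lambda_i/\lambda_j$ does not belong to $K$, and let $\omega$ be any real
number. Then
\begin{equation}
\label{ineq}
  \vert\lambda_1p_1+\cdots+\lambda_sp_s-\omega\vert
  \le\bigl(\max\{p_1,\dots,p_s\}\bigr)^{-(s-2)+\eps}
\end{equation}
holds for infinitely many $s$-tuples of primes.
\end{Theorem}

In particular, the conclusion holds whenever $\lambda$ is admissible and the
degree of $\lambda_1/\lambda_2$ is large enough in terms of $s$ and $\eps$.

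The number $s-2$ cannot be increased, whichever field is excluded. Indeed, take
positive algebraic $\lambda_1,\dots,\lambda_{s-1}$ which are linearly independent
over that field, and put $\lambda_s=-\sum_{j<s}j\lambda_j$. This vector is
admissible, and $\sum_j\lambda_jp_j=\sum_{j<s}\lambda_j(p_j-jp_s)$. As
$p_2\ne2p_s$, Schmidt's theorem (Lemma~\ref{schmidt}(c) below) shows that the
absolute value of this sum is $\gg(\max p_j)^{-(s-2)-\eps}$.
If all $s$ coefficients are linearly independent, one expects the exponent $s-1$.
But beyond $s-2$ there are fewer than $X$ integer solutions of size $X$, so the
problem is then sparser than the twin prime problem.

Theorem~\ref{main-thm} comes from a bound for the number of exceptions. Consider
a finite sequence of vectors with non-zero real algebraic coordinates. Let $K_r$
be the field generated by the ratios of the coordinates within each of the first
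$r$ vectors. We call the sequence a \emph{chain} if $K_r\ne K_{r-1}$ for every
$r\ge2$. A subsequence of a chain is a chain.

\begin{Theorem}
\label{chain-thm}
For every $s\ge3$ and $\eps>0$ there is an effectively computable $R=R(s,\eps)$
with the following property. Let $\lambda^{(1)},\dots,\lambda^{(R)}$ be a chain of
admissible vectors and let $\omega_1,\dots,\omega_R$ be real. Then, for at least
one $r$, inequality \eqref{ineq} with $\lambda=\lambda^{(r)}$ and
$\omega=\omega_r$ has infinitely many solutions in primes.
\end{Theorem}

For example, for all odd primes $q$ with fewer than $R(3,\eps)$ exceptions, and
for every $\omega$, there are infinitely many solutions of
\[
  \vert p_1+\sqrt2\,p_2-\sqrt q\,p_3-\omega\vert\le(\max p_j)^{-1+\eps}.
\]
We expect that $K=\Q$ is allowed in Theorem~\ref{main-thm}, but we cannot prove
it. Our argument does not determine $K$, and so it does not decide the question
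for any one prescribed form. Theorem~\ref{chain-thm} is similar in shape to a
result of Ramachandra \cite{Ramachandra} on the binary inequality
$\vert\lambda_1p_1-\lambda_2p_2\vert<p_1^\eps$.

We do not use the method of Davenport \& Heilbronn \cite{DH}, in which even
square-root cancellation in every exponential sum would lead only to the exponent
$s/2-1$. We work instead with Gowers norms and a sieve majorant, as Green \& Tao
\cite{GT} did for equations and Walker \cite{Walker} did for inequalities with
algebraic coefficients and fixed $\eta$. The idea of concatenating local norms
is due to Tao \& Ziegler \cite{TZ1}, who applied it to the primes in \cite{TZ2}.
Our section~\ref{sect:box} is a weighted form of the argument of Kravitz, Kuca \&
Leng \cite{KKL}; see also Green \& Sawhney \cite{GS}. What is new here is that we
concatenate over finitely many \emph{different inequalities}, and that the
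Subspace Theorem supplies the independence which this requires.

\section{Outline of the proof}
\label{sect:outline}

We may assume that $\eps<1$. Let $X$ tend to infinity, and put
\begin{equation}
\label{parameters}
  n=s-1,\qquad \sigma=\frac\eps4,\qquad \tau=\frac{\sigma}{4n},\qquad
  H=X^{1-\eps/(4s)},\qquad \Delta=H^{-(n-1)+\sigma}.
\end{equation}
Thus $H\ge X^{11/12}$ and $\Delta\le X^{-(s-2)+\eps/2}$. Let $\ell$ be the least
power of $2$ such that
\begin{equation}
\label{ell-choice}
  (\ell-1)\sigma\ge2(n^2+1),\qquad\text{and put}\qquad M=2^{3\ell^s}.
\end{equation}
The chain and the numbers $\omega_r$ are fixed. The symbols $O$, $o$, $\ll$ and
the words ``$X$ is large'' may depend on them. The constants $\gamma$, $C_0$, $C$
and $E$ introduced below depend at most on $s$ and $\eps$, and in particular not
on $R$. We write $e(\xi)=e^{2\pi i\xi}$, and $A$ denotes an arbitrarily large
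constant.

Let $w=w(X)$ tend to infinity sufficiently slowly, and let $W=\prod_{p\le w}p$
and $W^*=\prod_{p\le w}(1-1/p)$. We assume that $2\le W\le\log X$. Define
\[
  g(h)=
  \begin{cases}
    W^*\log(Wh+1)&\text{if $Wh+1$ is prime and $X^{1/2}\le h\le X^2$,}\\
    0&\text{otherwise,}
  \end{cases}
\]
and put $f=\gamma(g-1)$, where $\gamma>0$ is given by Lemma~\ref{majorant}.

All our integer random variables are of size $O(X)$. A random vector $z\in\Z^m$
is \emph{well distributed} if
\[
  \Pr(z\bmod q\in S)=\vert S\vert q^{-m}+O(H^{-\tau})
\]
uniformly for $q\le H^\tau$ and $S\subset(\Z/q\Z)^m$. This property is kept when
we delete coordinates, add an independent random vector, or put independent well
distributed vectors side by side. A \emph{step} is a well distributed random
integer of size $O(H)$. In a sum of steps the summands are always independent.

Let $T\ge1$ be a constant, to be chosen in section~\ref{sect:solution}. The
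letter $x$ always denotes the random integer in $[e^{-T}X,e^{2T}X]$ for which
$\Pr(x=h)$ is proportional to $1/h$. It is well distributed, and in this range
\begin{equation}
\label{x-law}
  \Pr(x=h)=\frac{1+o(1)}{3Th}.
\end{equation}
The \emph{box average} along a non-empty list of steps is
\begin{equation}
\label{box-def}
  \B(a_1,\dots,a_d)
  =\E\prod_{\alpha\in\{0,1\}^d}f\bigl(x+a_1^{\alpha_1}+\cdots+a_d^{\alpha_d}\bigr).
\end{equation}
Here $a_j^0$ and $a_j^1$ are copies of $a_j$, and all $2d+1$ variables are
independent. The order of the list does not matter. The average over
$(a_1^0,a_1^1)$ is a square. Hence the expectation in \eqref{box-def} is
non-negative, even when $x$ is fixed and $f$ is replaced by any other real
function.

In section~\ref{sect:solution} we construct a random $\bx\in\Z^s$ such that the
numbers $Wx_i+1$ always satisfy \eqref{ineq}. It is then enough to show that
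\[
  \I=\E\,g(x_1)\cdots g(x_s)
\]
is positive for arbitrarily large $X$. For each $j$, the integer vectors
$\bv\ll H$ with $v_j=0$ and $\lambda\cdot\bv\ll\Delta$ form a set of about
$H^\sigma$ points, which we call a \emph{fibre}. If $\I=0$, a box average along
the projections of the fibres to one coordinate must be large.

These sets are too thin for us to estimate any single such average. However,
projections of fibres of $\ell$ different members of a chain add up to a step
which is spread over an interval of length $H$ (section~\ref{sect:sums}).
Consequently, if many members of the chain had a large box average, then $f$
would have a large Gowers norm on such intervals (section~\ref{sect:box}). This
is known to be false.

\section{Lemmas}

We first state the three results that we take from the literature.

\begin{Lemma}[Schmidt \cite{Schmidt}, Chapter VI, \S1]
\label{schmidt}
Let $m\ge2$ and $\delta>0$.
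\begin{itemize}
\item[(a)] Let $L_1,\dots,L_m$ be linearly independent linear forms in $m$
variables with real algebraic coefficients. The non-zero $k\in\Z^m$ with
$\vert L_1(k)\cdots L_m(k)\vert<\vert k\vert^{-\delta}$ lie in finitely many
proper rational subspaces.
\end{itemize}
Let further $\theta=(\theta_1,\dots,\theta_{m-1},1)$ have real algebraic
coordinates, linearly independent over $\Q$. Then
\begin{itemize}
\item[(b)] $\vert k_m\vert^{1+\delta}\prod_{j<m}\vert k_j-\theta_jk_m\vert\gg1$
for all $k\in\Z^m$ with $k_m\ne0$;
\item[(c)] $\vert\theta\cdot k\vert\gg\vert k\vert^{-(m-1)-\delta}$ for all
non-zero $k\in\Z^m$.
\end{itemize}
\end{Lemma}

For a real function $F$ with finite support and an interval $J$, put
\[
  \Vert F\Vert_{U^D(\Z)}^{2^D}
  =\sum_{y\in\Z,\ h\in\Z^D}\ \prod_{\alpha\in\{0,1\}^D}F(y+\alpha\cdot h),
  \qquad
  \Vert F\Vert_{U^D(J)}=\frac{\Vert F1_J\Vert_{U^D(\Z)}}{\Vert1_J\Vert_{U^D(\Z)}}.
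\]
The second definition makes sense for any real $F$.

\begin{Lemma}[Matom\"aki, Shao, Tao \& Ter\"av\"ainen \cite{MSTT}, Theorem 1.5(i)]
\label{gowers}
Fix $D\ge1$ and $\delta>0$. If $w$ is large enough, $y$ is large enough in terms
of $w$, and $y^{5/8+\delta}\le Y\le y^{1-\delta}$, then
\[
  \bigl\Vert W^*\Lambda(W\cdot{}+1)-1\bigr\Vert_{U^D((y,y+Y])}\le\delta,
\]
where $\Lambda$ is the von Mangoldt function.
\end{Lemma}

Fix a smooth $\chi:\R\to[0,1]$, supported in $[-1,1]$, with $\chi(0)=1$. Put
$c_\chi=\int_0^\infty\chi'(\xi)^2\,\dx\xi$, $Z=H^{\tau/(10M)}$ and
\[
  \nu_0(h)=\frac{W^*\log Z}{c_\chi}
  \Bigl(\sum_{d\mid Wh+1}\mu(d)\,\chi\Bigl(\frac{\log d}{\log Z}\Bigr)\Bigr)^2.
\]
By a \emph{system} we mean a finite set of non-zero homogeneous linear forms with
integer coefficients, independent of $X$, no two of which are proportional. The
next estimate is of Goldston--Y\i ld\i r\i m type.

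\begin{Lemma}[\cite{CFZ}, Proposition 8.3]
\label{GY}
Let $\Psi$ be a system of $m\le M$ forms, and let $z$ be uniformly distributed on
a product of intervals, each containing at least $Z^{10m}$ integers. If $w$ grows
sufficiently slowly, then $\E\prod_{\psi\in\Psi}\nu_0(\psi(z))=1+o(1)$.
\end{Lemma}

Our majorant is $\nu=(1+\nu_0)/2$. By the divisor bound, $\nu(h)\le X^{o(1)}$ for
$h\ll X$.

\begin{Lemma}
\label{majorant}
There is $\gamma=\gamma(s,\eps)\in(0,1/2]$ such that $\gamma g\le\nu$, and hence
$\vert f\vert\le\nu$. If $\Psi$ is a system of at most $M$ forms and $z$ is well
distributed, then
\begin{equation}
\label{linear-forms}
  \E\prod_{\psi\in\Psi}\nu(\psi(z))=1+o(1).
\end{equation}
\end{Lemma}

\begin{pf}
If $g(h)\ne0$, then $Wh+1$ is a prime larger than $Z$. Hence
$\nu_0(h)=W^*\log Z/c_\chi$, while $g(h)\le3W^*\log X$. The ratio $\log Z/\log X$
depends only on $s$ and $\eps$, and this gives $\gamma$.

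It suffices to prove \eqref{linear-forms} with $\nu_0$ in place of $\nu$. On
expanding the squares, the product becomes a linear combination of at most
$Z^{2M}$ indicator functions, with coefficients $O((\log X)^M)$. Each of these
functions is periodic to a modulus $q\le Z^{2M}\le H^\tau$. So the expectation is
the same for all well distributed $z$, up to an error
$O(Z^{2M}H^{-\tau}(\log X)^M)=o(1)$. Now take $z$ uniform on a cube of side
$\lfloor X\rfloor$ and apply Lemma~\ref{GY}.
\qed
\end{pf}

The last lemma of this section is a version of the generalized von Neumann
theorem of Green \& Tao \cite{GT}. We say that a form \emph{involves} a random
vector if some coordinate of that vector has a non-zero coefficient in it.

\begin{Lemma}
\label{CS}
Let $m\ge1$ and let $z,t,a_1,\dots,a_m$ be independent well distributed random
vectors. Let $\Psi$ be a system of forms in their coordinates, with
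$2^{m+1}\vert\Psi\vert\le M$. Let $\Psi_0$ be the set of forms in $\Psi$ which
involve all of $a_1,\dots,a_m$. Assume that a form in $\Psi$ involves $t$ if and
only if it is not in $\Psi_0$. Let $F=F(z,a_1,\dots,a_m)$ and $f_\psi$ be real
functions with $\vert F\vert\le\prod_{\psi\in\Psi_0}\nu(\psi)$ and
$\vert f_\psi\vert\le\nu$. Then
\[
  \Bigl\vert\E\,F\prod_{\psi\in\Psi\setminus\Psi_0}f_\psi(\psi)\Bigr\vert^{2^m}
  \le\E\prod_{\alpha\in\{0,1\}^m}F(z,a_1^{\alpha_1},\dots,a_m^{\alpha_m})+o(1).
\]
\end{Lemma}

\begin{pf}
We shall replace some of the vectors by pairs of independent copies, so that each
form acquires several copies. These still make up a system. Indeed, distinct
copies of one form involve different vectors, and proportional copies of two
forms would make the two forms proportional. There will never be more than
$2^{m+1}\vert\Psi\vert$ copies, so \eqref{linear-forms} applies throughout.

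Write $[i]=\{1,\dots,i\}$. For $B\subsetneq[m]$, let $F_B$ be the product of the
$f_\psi(\psi)$ over those $\psi$ which involve $a_j$ precisely for $j\in B$. Let
$N_B$ be the same product with $\nu$ in place of $f_\psi$, and put $F_{[m]}=F$.
For $0\le i\le m$ set
\[
  Q_i=\E\prod_{B\subset[m]}\ \prod_{\alpha\in\{0,1\}^{B\cap[i]}}G_{B,i}^{\,\alpha},
  \qquad
  G_{B,i}=\begin{cases}F_B&\text{if $[i]\subset B$,}\\N_B&\text{otherwise.}\end{cases}
\]
The superscript $\alpha$ means that $a_j$ is replaced by $a_j^{\alpha_j}$ for
$j\in B\cap[i]$. Thus $Q_0$ is the expectation to be bounded.

The factors of $Q_{i-1}$ with $i\notin B$ do not depend on $a_i$. Their product
is bounded in absolute value by the product of the corresponding $N_B^\alpha$,
whose expectation is $1+o(1)$. The Cauchy--Schwarz inequality with this weight
gives $Q_{i-1}^2\le(1+o(1))Q_i$. Therefore
\[
  \vert Q_0\vert^{2^m}\le(1+o(1))Q_m=(1+o(1))\,\E\,F^*N^*,
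\]
where $F^*=\prod_\alpha F^\alpha$, and $N^*$ is the product of $\nu$ over all
copies of the forms outside $\Psi_0$.

Let $\nu^*$ be the product of $\nu$ over all copies of the forms in $\Psi_0$.
Then $\vert F^*\vert\le\nu^*$, and neither function depends on $t$. Hence
\[
  \vert\E\,F^*(N^*-1)\vert^2\le\E\,\nu^*\cdot\E\,\nu^*(\E_tN^*-1)^2 .
\]
Expand the square, using two copies of $t$. Every form in $N^*$ involves $t$, so
\eqref{linear-forms} shows that the last expectation is $1-2+1+o(1)$. Thus
$\E\,F^*N^*=\E\,F^*+o(1)$. Since $\E\,F^*=O(1)$, the lemma follows.
\qed
\end{pf}

\section{The fibres}
\label{sect:fibres}

Call $\theta=(\theta_1,\dots,\theta_{n-1},1)$ \emph{normalized} if its coordinates
are real algebraic and linearly independent over $\Q$. For such a $\theta$ we
define a norm on $\R^n$ by
\[
  \Vert\zeta\Vert_\theta
  =\max\Bigl\{\Delta\vert\zeta_n\vert,\ H\max_{j<n}\vert\zeta_j-\theta_j\zeta_n\vert\Bigr\}.
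\]

\begin{Lemma}
\label{separation}
If $X$ is large, then $\Vert k\Vert_\theta>H^{2\tau}$ for every non-zero
$k\in\Z^n$.
\end{Lemma}

\begin{pf}
Suppose that $k\ne0$ and $\Vert k\Vert_\theta\le H^{2\tau}$. Then
$0<\vert k_n\vert\le H^n$ and
\[
  \vert k_n\vert\prod_{j<n}\vert k_j-\theta_jk_n\vert
  \le\frac{H^{2n\tau}}{\Delta H^{n-1}}=H^{-\sigma/2}.
\]
For large $X$ this contradicts Lemma~\ref{schmidt}(b) with $\delta=\tau$.
\qed
\end{pf}

\begin{Lemma}
\label{poisson}
Let $\Omega$ be a smooth function on $\R^n$, supported in a fixed compact set,
whose derivatives of each order are $O(1)$. Let $H\le Y\le X$, $\beta\in\R$ and
\[
  \Phi(v)=\Omega\Bigl(\frac{v_1}Y,\dots,\frac{v_{n-1}}Y,\frac{\theta\cdot v-\beta}\Delta\Bigr),
  \qquad
  S(\zeta)=\sum_{v\in\Z^n}\Phi(v)e(\zeta\cdot v).
\]
If there is $k\in\Z^n$ with $\Vert k-\zeta\Vert_\theta\le H^\tau$, then
$S(\zeta)=\widehat\Phi(k-\zeta)+O(X^{-A})$. Otherwise $S(\zeta)\ll X^{-A}$. The
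second case occurs whenever $\zeta\in q^{-1}\Z^n\setminus\Z^n$ with $q\le H^\tau$.
\end{Lemma}

\begin{pf}
By Poisson summation, $S(\zeta)=\sum_k\widehat\Phi(k-\zeta)$. A linear change of
variables gives
\begin{equation}
\label{transform}
  \vert\widehat\Phi(\zeta)\vert
  =\Delta Y^{n-1}\bigl\vert\widehat\Omega\bigl(Y(\zeta_1-\theta_1\zeta_n),\dots,
  Y(\zeta_{n-1}-\theta_{n-1}\zeta_n),\Delta\zeta_n\bigr)\bigr\vert,
\end{equation}
and this is $\ll X^n(1+\Vert\zeta\Vert_\theta)^{-A'}$ for any fixed $A'$.
By Lemma~\ref{separation}, at most one $k$ has
$\Vert k-\zeta\Vert_\theta\le H^\tau$, and for $L\ge1$ only $O(L^n)$ points $k$
have $\Vert k-\zeta\Vert_\theta\le L$. Summing over dyadic ranges, we find that
the terms with $\Vert k-\zeta\Vert_\theta>H^\tau$ contribute $O(X^{-A})$. For the
last assertion, note that
$\Vert k-\zeta\Vert_\theta=\Vert qk-q\zeta\Vert_\theta/q>H^\tau$.
\qed
\end{pf}

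Fix a smooth even $\phi\ge0$, supported in $[-1,1]$, with $\int\phi=1$. In
Lemma~\ref{poisson} take $Y=H$, $\beta=0$ and
$\Omega(\xi_1,\dots,\xi_n)=\phi(\xi_1)\cdots\phi(\xi_n)$. Then
$S(0)=H^\sigma+O(X^{-A})$. Let $v_\theta\in\Z^n$ be the random vector with law
$\Phi/S(0)$, and let $a_\theta$ be its first coordinate. We always have
\begin{equation}
\label{fibre-size}
  v_\theta\ll H,\qquad\vert\theta\cdot v_\theta\vert\le\Delta,\qquad
  \vert a_\theta\vert\le H.
\end{equation}
The last assertion of Lemma~\ref{poisson} and Fourier inversion modulo $q$ show
that $v_\theta$ is well distributed. In particular, $a_\theta$ is a step.

\section{The sums of fibres}
\label{sect:sums}

In this section $\theta^{(1)},\dots,\theta^{(\ell)}$ is a chain of normalized
vectors. Its field $K_r$ is generated by the coordinates of
$\theta^{(1)},\dots,\theta^{(r)}$, and $\theta^{(r)}\notin K_{r-1}^n$ for
$r\ge2$. We write $\be=(1,0,\dots,0)\in\R^n$.

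Each step $a_{\theta^{(r)}}$ takes only about $H^\sigma$ values, so its Fourier
transform is large at many points. We show that these transforms cannot all be
large at the same point, except near the origin.

\begin{Lemma}
\label{no-resonance}
Let $X$ be large and $\vert\xi\vert\le1/2$. Suppose that there are
$k^{(1)},\dots,k^{(\ell)}\in\Z^n$ with
\begin{equation}
\label{resonance}
  \Vert k^{(r)}-\xi\be\Vert_{\theta^{(r)}}\le H^\tau\qquad(1\le r\le\ell).
\end{equation}
Then $\vert\xi\vert\le H^{-1+3\tau/2}$.
\end{Lemma}

\begin{pf}
Suppose that there is a counterexample $\xi(X)$,
$\bk(X)=(k^{(1)},\dots,k^{(\ell)})$ for each $X$ in an unbounded set. Let
$\U\subset\R^{n\ell}$ be a rational subspace of least dimension which contains
$\bk(X)$ for an unbounded set of $X$, and keep only these $X$. Then any proper
rational subspace of $\U$ contains $\bk(X)$ only for bounded $X$.

Put $\delta=H^{-1+\tau}$ and $Q=H^\tau/\Delta$, so that $1\le Q\le H^n$. Consider
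the linear forms
\[
  \Xi=k_1^{(1)}-\theta_1^{(1)}k_n^{(1)},\qquad
  L_{r,j}=k_j^{(r)}-\theta_j^{(r)}k_n^{(r)}-1_{j=1}\,\Xi
  \qquad(2\le r\le\ell,\ 1\le j<n).
\]
By \eqref{resonance}, at the point $\bk(X)$ we have
\begin{equation}
\label{small-forms}
  \Xi=\xi+O(\delta),\qquad L_{r,j}\ll\delta,\qquad k^{(r)}\ll Q.
\end{equation}
We regard all forms as functions on $\U$. Let $\mathcal A_r$ be the real span of
the coordinates of $k^{(1)},\dots,k^{(r)}$. Let
$\mathcal L_r\subset\mathcal A_r$ be the real span of the $L_{r',j}$ with
$r'\le r$, so that $\mathcal L_1=0$. For $r\ge2$ put
\[
  d_r=\dim\mathcal A_r-\dim\mathcal A_{r-1}\le n,\qquad
  d_r'=\dim\mathcal L_r-\dim\mathcal L_{r-1}.
\]
We claim that
\begin{equation}
\label{increments}
  d_r'\ge\min\{d_r,n-1\}\qquad\text{and}\qquad d_r'\ge1.
\end{equation}

For the first bound, consider the subspace of $\U$ on which
$k^{(1)}=\cdots=k^{(r-1)}=0$. Both $\Xi$ and $\mathcal L_{r-1}$ vanish there, and
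$k^{(r)}$ runs over a rational subspace $V\subset\R^n$ of dimension $d_r$. The
common kernel of $L_{r,1},\dots,L_{r,n-1}$ in $V$ is $V\cap\R\theta^{(r)}$. Hence
$d_r'\ge d_r-\dim(V\cap\R\theta^{(r)})$. The coordinates of $\theta^{(r)}$ are
linearly independent over $\Q$, so this intersection is zero unless $V=\R^n$.
The first bound follows.

For the second bound, suppose that $d_r'=0$. Let $\mathcal Z$ be the common kernel
of $\mathcal L_{r-1}$ in $\U$. All the $L_{r,j}$ vanish on $\mathcal Z$, that is,
\begin{equation}
\label{on-Z}
  k^{(r)}-\Xi\be=k_n^{(r)}\theta^{(r)}\qquad\text{on $\mathcal Z$.}
\end{equation}
The space $\mathcal Z$ has a basis of vectors with coordinates in $K_{r-1}$. At
such a vector, the left side of \eqref{on-Z} lies in $K_{r-1}^n$ and $k_n^{(r)}$
lies in $K_{r-1}$. Since $\theta^{(r)}\notin K_{r-1}^n$, both sides are zero.
Therefore $k_1^{(r)}-\Xi$ vanishes on $\mathcal Z$, and so it belongs to
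$\mathcal L_{r-1}$. By \eqref{small-forms}, $\xi$ is then within $O(\delta)$ of
the integer $k_1^{(r)}$. This is impossible for large $X$, because
$H^{-1+3\tau/2}<\vert\xi\vert\le1/2$. Thus \eqref{increments} is proved, and in
particular $\dim\U\ge\ell-1\ge2$.

Choose a basis of $\mathcal L_\ell$ among the $L_{r,j}$, and complete it with
coordinates to a basis of $\mathcal A_\ell$, which is the dual space of $\U$. By
\eqref{small-forms}, the product of these forms at $\bk(X)$ is
\[
  \ll Q^{n}\prod_{r=2}^\ell\delta^{d_r'}Q^{d_r-d_r'}.
\]
We bound each factor by means of \eqref{increments}. If $d_r\le d_r'$, it is at
most $\delta$. Otherwise $d_r=n$ and $d_r'=n-1$, and it equals
$\delta^{n-1}Q=H^{n\tau-\sigma}$. In both cases it is at most $H^{-\sigma/2}$.
By \eqref{ell-choice}, the whole product is
\[
  \ll H^{n^2-(\ell-1)\sigma/2}\le H^{-1}\ll\vert\bk(X)\vert^{-1/n}.
\]
Apply Lemma~\ref{schmidt}(a) to the lattice $\U\cap\Z^{n\ell}$, with exponent
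$1/(2n)$. It shows that for large $X$ the points $\bk(X)$ lie in finitely many
proper rational subspaces of $\U$. This contradicts the choice of $\U$.
\qed
\end{pf}

\begin{Lemma}
\label{spread}
Let $C_0=1+\int_\R\vert\widehat\phi(\xi)\vert\,\dx\xi$. If $X$ is large, then for
every integer $h$
\[
  \Pr\bigl(a_{\theta^{(1)}}+\cdots+a_{\theta^{(\ell)}}=h\bigr)\le\frac{C_0}H .
\]
\end{Lemma}

\begin{pf}
The probability is at most
\[
  \int_{-1/2}^{1/2}\prod_{r=1}^\ell\bigl\vert\E\,e(\xi a_{\theta^{(r)}})\bigr\vert\,\dx\xi .
\]
If $\vert\xi\vert>H^{-1+3\tau/2}$, one of the factors is $O(X^{-A})$, by
Lemmas~\ref{poisson} and \ref{no-resonance}. For the remaining $\xi$ we have
$\Vert\xi\be\Vert_{\theta^{(1)}}\le H^{3\tau/2}$. By Lemma~\ref{separation}, only
$k=0$ can then occur in Lemma~\ref{poisson}, and \eqref{transform} shows that the
first factor is at most $\vert\widehat\phi(H\xi)\vert+O(X^{-A})$. All the factors
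are at most $1$, and the lemma follows on integrating.
\qed
\end{pf}

\section{The box averages}
\label{sect:box}

All lists of steps in this section have at most $\ell^s$ members. By
Lemma~\ref{majorant}, every box average lies between $0$ and $1+o(1)$.

If $h\ll H$, the laws of $x$ and $x+h$ differ by $O(H/X)$ in total variation, and
all our integrands are at most $X^{o(1)}$ in absolute value. So we may
\emph{shift} $x$ by any $O(H)$ function of the other variables, at the cost of an
error $o(1)$.

For a non-empty list $\bb=(b_1,\dots,b_m)$ we use the random functions
\[
  P(y)=\prod_{\alpha\in\{0,1\}^m}f\Bigl(y+\sum_jb_j^{\alpha_j}\Bigr),\qquad
  N(y)=\prod_{\alpha\in\{0,1\}^m}\nu\Bigl(y+\sum_jb_j^{\alpha_j}\Bigr).
\]
Finally, $u$ denotes the step which is uniform on $\{1,\dots,U\}$, where
$U=\lceil4\ell H\rceil$.

\subsection{The uniform step}

\begin{Lemma}
\label{uniform-step}
Let $\bb$ be a non-empty list of steps.
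\begin{itemize}
\item[(a)] We have $\B(\bb)^2\le\B(\bb,u)+o(1)$.
\item[(b)] If $a$ is the sum in Lemma~\ref{spread}, then
$\B(\bb,a)\le10\ell C_0\,\B(\bb,u)+o(1)$.
\item[(c)] If $u$ is repeated $D\ge2$ times, then $\B(u,\dots,u)=o(1)$.
\end{itemize}
\end{Lemma}

\begin{pf}
(a) After a shift, $\B(\bb)=\E\,\E_uP(x+u)+o(1)$. Moreover
$\E(\E_uP(x+u))^2=\B(\bb,u)$. Now apply the Cauchy--Schwarz inequality.

(b) A shift gives
\[
  \B(\bb,a)=\sum_h\Pr(a^1-a^0=h)\,\E\,P(x)P(x+h)+o(1),
\]
and the same holds with $u$ in place of $a$. Each $\E\,P(x)P(x+h)$ is
non-negative, being the box average of $f(\cdot)f(\cdot+h)$ along $\bb$. The
probability vanishes for $\vert h\vert>2\ell H$. For the other $h$,
Lemma~\ref{spread} gives
\[
  \Pr(a^1-a^0=h)\le\frac{C_0}H\le\frac{10\ell C_0}{2U}\le10\ell C_0\Pr(u^1-u^0=h).
\]

(c) Put $f_1=\gamma(W^*\Lambda(W\cdot{}+1)-1)$. The functions $f$ and $f_1$ differ
at only $O((WX)^{1/2})$ of the integers concerned, so we may replace $f$ by $f_1$.
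Fix $x$, put $J=(x,x+DU]$, and regard $f_11_J$ as a function on $\Z/5DU\Z$. We
must bound the sum of the product in \eqref{box-def} over the $U^{2D}$ choices of
the $u_j^0,u_j^1$.

If one pair $(u_j^0,u_j^1)$ is fixed, the sum over the other pairs is
non-negative, because $D\ge2$. So we may extend the range of each pair in turn to
all pairs of residues. The extended sum is
\[
  (5DU)^{D-1}\Vert f_11_J\Vert_{U^D(\Z)}^{2^D}\ll U^{2D}\Vert f_1\Vert_{U^D(J)}^{2^D}.
\]
By Lemma~\ref{gowers} this is $o(U^{2D})$, uniformly in $x$, since $w$ grows
slowly.
\qed
\end{pf}

\subsection{Adding two steps}

We write $\E_r$ for the mean over a fixed finite set of indices.

\begin{Lemma}
\label{doubling}
Let $\bb$ be a list of $m\ge1$ steps. For each index $r$, let $\bc_r$ be a list of
$d\ge0$ steps and let $a_r$ be a step. Assume that $m+2d+1\le\ell^s$. Then
\[
  \bigl(\E_r\,\B(\bb,\bc_r,a_r)\bigr)^{2^{2d+1}}
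  \le\E_{r,r'}\,\B(\bb,\bc_r,\bc_{r'},a_r+a_{r'})+o(1).
\]
\end{Lemma}

\begin{pf}
For $1\le j\le d+1$, let $c_j$ and $c_j'$ be independent copies of the $j$-th
member of the list $(\bc_r,a_r)$. Put $h_j=c_j'-c_j$ and
\[
  G_r(y)=\prod_{\alpha\in\{0,1\}^{d+1},\ \alpha\ne0}P(y+\alpha\cdot h).
\]
Define $\widetilde G_{r'}$ in the same way, with new variables $\tilde c_j$,
$\tilde c_j'$, $\tilde h_j$ attached to $r'$, but with the same $P$. A shift gives
$\B(\bb,\bc_r,a_r)=\E\,P(x)G_r(x)+o(1)$. We have $\vert P\vert\le N$ and
$\E\,N(x)=1+o(1)$. The Cauchy--Schwarz inequality in $x$ and the $b_j^0,b_j^1$
therefore yields
\begin{equation}
\label{first-CS}
  \bigl(\E_r\,\B(\bb,\bc_r,a_r)\bigr)^2
  \le\E_{r,r'}\,\E\,N(x)G_r(x)\widetilde G_{r'}(x)+o(1).
\end{equation}
Fix $r$ and $r'$. The arguments of $\nu$ and $f$ on the right are at most
$2^{m+d+2}$ distinct linear forms. In each of them $x$ has coefficient $1$, so
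they make up a system, and they still do after the shifts below. We apply
Lemma~\ref{CS} twice. Its size condition holds because $2^{m+3d+5}\le M$.

We first remove $N$. Shift $x$ by $S=\sum_{j\le d+1}(c_j+\tilde c_j)$. The forms
in $N(x+S)$ involve all the $c_j,\tilde c_j$ and none of the
$c_j',\tilde c_j'$. A form in $G_r(x+S)$ has $\alpha_j=1$ for some $j$, and then
it involves $c_j'$ but not $c_j$. The same is true for $\widetilde G_{r'}$. So
Lemma~\ref{CS} applies, with the $c_j,\tilde c_j$ as the variables to be
duplicated, with $t$ made of the $c_j',\tilde c_j'$, and with $z$ made of $x$ and
the $b_j^0,b_j^1$. As $\nu\ge1/2$, we may take $F=2^{-2^m}(N(x+S)-1)$. When the
resulting product of factors $N-1$ is expanded, each term has expectation
$\pm1+o(1)$ by \eqref{linear-forms}, and the main terms cancel. Thus
\begin{equation}
\label{remove-N}
  \E\,N(x)G_r(x)\widetilde G_{r'}(x)=\E\,G_r(x)\widetilde G_{r'}(x)+o(1).
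\end{equation}

In the expectation on the right, shift $x$ by $S'=\sum_{j\le d}(c_j+\tilde c_j)$,
and put
\[
  F=P(x+S'+h_{d+1})\,P(x+S'+\tilde h_{d+1}).
\]
All the other factors have $\alpha_j=1$ for some $j\le d$. If $d\ge1$, we apply
Lemma~\ref{CS} as before, but only with the indices $j\le d$, and with $h_{d+1}$
and $\tilde h_{d+1}$ included in $z$. We obtain
\begin{equation}
\label{second-CS}
  \bigl\vert\E\,G_r(x)\widetilde G_{r'}(x)\bigr\vert^{2^{2d}}
  \le\E\prod_{\alpha\in\{0,1\}^{2d}}F^\alpha+o(1).
\end{equation}
Now shift $x$ by $c_{d+1}+\tilde c_{d+1}$. This replaces $h_{d+1}$ and
$\tilde h_{d+1}$ by $c_{d+1}'+\tilde c_{d+1}$ and $c_{d+1}+\tilde c_{d+1}'$, which
are independent copies of $a_r+a_{r'}$. Hence the right side of \eqref{second-CS}
is $\B(\bb,\bc_r,\bc_{r'},a_r+a_{r'})+o(1)$. If $d=0$, the same shift shows
directly that $\E\,G_r(x)\widetilde G_{r'}(x)$ has this value. The lemma now
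follows from \eqref{first-CS}, \eqref{remove-N} and Jensen's inequality.
\qed
\end{pf}

\subsection{The mean over a chain}

\begin{Lemma}
\label{bessel}
Let $1\le d\le n$. For each $j\le d$, let $\theta^{(1,j)},\dots,\theta^{(R,j)}$ be
a chain of normalized vectors. Put $a_{r,j}=a_{\theta^{(r,j)}}$ and
$\ba_r=(a_{r,1},\dots,a_{r,d})$. There are $C,E\ge1$, depending only on $s$ and
$\eps$, such that
\[
  \Bigl(\frac1R\sum_{r=1}^R\B(\ba_r)\Bigr)^E\le\frac CR+o(1).
\]
\end{Lemma}

\begin{pf}
For quantities $V$, $V'$ between $0$ and $1+o(1)$, write $V\preceq V'$ if
\[
  V^E\le C(V'+1/R)+o(1)
\]
for some $C,E\ge1$ depending only on $s$ and $\eps$. This relation is transitive.
By Jensen's inequality, it is preserved when both sides are averaged over a
parameter on which $C$ and $E$ do not depend.

Define $D_0=0$ and $D_d=1+\ell D_{d-1}$, so that $d\le D_d\le\ell^d$. Let
$u^{[D]}$ be the list of $D$ copies of $u$. We prove by induction on $d\ge0$ that
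\begin{equation}
\label{induction}
  \E_r\,\B(\bb,\ba_r)\preceq\B(\bb,u^{[D_d]})
\end{equation}
for every non-empty list $\bb$ of at most $\ell^s-D_d$ steps, with constants that
do not depend on $\bb$. There is nothing to prove for $d=0$.

Let $d\ge1$, and let $\ba_r'$ consist of the first $d-1$ members of $\ba_r$. Apply
Lemma~\ref{doubling} with $r$ as the index, then with pairs $(r_1,r_2)$ as the
index, and so on. After $\log_2\ell$ applications we get
\[
  \E_r\,\B(\bb,\ba_r)\preceq
  \E_{r_1,\dots,r_\ell}\,
  \B\bigl(\bb,\ba_{r_1}',\dots,\ba_{r_\ell}',a_{r_1,d}+\cdots+a_{r_\ell,d}\bigr).
\]
The tuples with a repeated index contribute at most $\ell^2/R+o(1)$. For any other
tuple, the vectors $\theta^{(r_i,d)}$, arranged by increasing index, form a chain.
So Lemma~\ref{uniform-step}(b) gives
\[
  \E_r\,\B(\bb,\ba_r)\preceq
  \E_{r_1,\dots,r_\ell}\,\B(\bb,\ba_{r_1}',\dots,\ba_{r_\ell}',u).
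\]
Fix $r_2,\dots,r_\ell$, and apply the induction hypothesis to the mean over $r_1$,
with all the steps outside $\ba_{r_1}'$ in the role of $\bb$. This replaces
$\ba_{r_1}'$ by $u^{[D_{d-1}]}$. Treating $r_2,\dots,r_\ell$ in the same way, we
arrive at \eqref{induction}. No list in this process has more than $D_d$ members
besides those of $\bb$, so the restriction on lengths is respected.

Finally, parts (a) and (c) of Lemma~\ref{uniform-step} and \eqref{induction} with
$\bb=(u)$ give
\[
  \E_r\,\B(\ba_r)\preceq\E_r\,\B(u,\ba_r)\preceq\B(u^{[D_d+1]})=o(1),
\]
which is the assertion.
\qed
\end{pf}

\section{The random solution}
\label{sect:solution}

Let $(\lambda,\omega)$ be one of the $R$ pairs in Theorem~\ref{chain-thm}, and put
$\omega'=(\omega-\lambda_1-\cdots-\lambda_s)/W$. The ratios $\lambda_i/\lambda_j$
may be very large or very small, and their size must not affect $R$. For this
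reason we spread the solution over a long range of scales.

\subsection{Construction}

The hyperplane $\Pi=\lambda^\perp$ meets $(0,\infty)^s$. Take a smooth probability
density on $\Pi$ with compact support in $(0,\infty)^s$. Choose $T\ge1$, the same
for all $R$ pairs, such that this support lies in $(e^{-T},e^T)^s$. Multiply a
random point with this density by $e^{t}$, where $t$ is independent and uniform on
$[0,T]$. The product has a smooth density $\Theta$ on $\Pi$, with compact support
in the cube $(e^{-T},e^{2T})^s$. The logarithm of its $i$-th coordinate has
density at most $1/T$. So that coordinate has a continuous density $\rho_i$ with
\begin{equation}
\label{rho}
  \rho_i(\xi)\le\frac1{T\xi}.
\end{equation}
Extend $\Theta$ to a smooth non-negative function on $\R^s$ with compact support
in the same open cube. Let $\by\in\Z^s$ be the random vector with law
proportional to
\begin{equation}
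\label{y-weight}
  \Theta\Bigl(\frac yX\Bigr)\,\phi\Bigl(\frac{\lambda\cdot y-\omega'}\Delta\Bigr).
\end{equation}

\begin{Lemma}
\label{base-point}
For large $X$ the vector $\by$ is well defined and well distributed. If $z$ is the
sum of $\by$ and an independent integer vector of size $O(H)$, then
$\Pr(z_i=h)\le4\Pr(x=h)$ for all $i$ and $h$.
\end{Lemma}

\begin{pf}
Fix $i$ and a value $y_i=h\ll X$. Delete $\lambda_i$ from $\lambda$ and divide by
the last remaining coordinate $\lambda_j$; this gives a normalized vector
$\theta$. As a function of the other $n$ coordinates of $y$, the weight
\eqref{y-weight} has the shape required in Lemma~\ref{poisson}, with $Y=X$ and
$\beta=(\omega'-\lambda_ih)/\lambda_j$, uniformly in $h$. So its sum over these
coordinates equals its integral, up to $O(X^{-A})$. On the support of the weight,
$y/X$ is within $O(1/X)$ of $\Pi$. Hence the sum is
\[
  \Delta X^{n-1}\bigl(\kappa_i\rho_i(h/X)+O(1/X)\bigr),
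\]
where $\kappa_i>0$ does not depend on $h$ or $X$. Summing over $h$, we see that
the total weight is $(\kappa_i+o(1))\Delta X^n$. Together with \eqref{rho}, this
gives
\[
  \Pr(y_i=h)\le\frac{1+o(1)}{Th}.
\]
Since $H=o(X)$, the same bound holds for $z_i$, and $z_i$ stays in
$[e^{-T}X,e^{2T}X]$. The stated inequality follows from \eqref{x-law}.

Let now $\zeta\in q^{-1}\Z^s\setminus\Z^s$ with $q\le H^\tau$. Choose $i$ such that
some coordinate of $\zeta$ other than $\zeta_i$ is not an integer. Applying
Lemma~\ref{poisson} for each value of $y_i$, we get
$\E\,e(\zeta\cdot\by)\ll X^{-A}$. So $\by$ is well distributed.
\qed
\end{pf}

For $i\ne j$, delete $\lambda_j$ from $\lambda$, move $\lambda_i$ to the first
place, and divide by the last coordinate. As $\lambda$ is admissible, the result
is a normalized vector $\theta(i,j)$. Define $\bv_{ij}\in\Z^s$ by returning the
coordinates of $v_{\theta(i,j)}$ to their original places and inserting $0$ in the
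$j$-th place. The $i$-th coordinate of $\bv_{ij}$ is the step $a_{\theta(i,j)}$.
Taking all these vectors independent, we put
\[
  \bx=\by+\sum_{i\ne j}\bv_{ij},\qquad\I=\E\,g(x_1)\cdots g(x_s).
\]
By \eqref{fibre-size}, we always have $x_i\asymp X$ and
$\lambda\cdot\bx-\omega'\ll\Delta$. The numbers $p_i=Wx_i+1$ therefore satisfy
$p_i\asymp WX$ and
\[
  \vert\lambda_1p_1+\cdots+\lambda_sp_s-\omega\vert\ll W\Delta
  =o\bigl((WX)^{-(s-2)+\eps}\bigr).
\]
Consequently, if \eqref{ineq} has only finitely many solutions in primes, then
$\I=0$ for all large $X$.

\subsection{Lower bound for the box averages}

For $1\le i\le s$ let $J_i=\{2,\dots,s\}\setminus\{i\}$. This set is not empty,
since $s\ge3$. Let $\B_i$ be the box average along the steps $a_{\theta(i,j)}$
with $j\in J_i$.

\begin{Lemma}
\label{large-box}
If $\I=0$ for all large $X$, then
\[
  \B_1+\cdots+\B_s\ge\frac14\Bigl(\frac{\gamma^s}s\Bigr)^{2^s}+o(1).
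\]
\end{Lemma}

\begin{pf}
Put $\I_i=\E\,f(x_i)\prod_{j>i}\gamma g(x_j)$. From the identity
\[
  g(x_1)\cdots g(x_s)-1=\sum_{i=1}^s(g(x_i)-1)\prod_{j>i}g(x_j)
\]
we see that $\max_i\vert\I_i\vert\ge\gamma^s/s$. So it suffices to prove that
\begin{equation}
\label{von-neumann}
  \vert\I_i\vert^{2^{\vert J_i\vert}}\le4\B_i+o(1)\qquad(1\le i\le s).
\end{equation}

We use Lemma~\ref{CS}, identifying each $\bv_{ij}$ with the well distributed
vector $v_{\theta(i,j)}$. The vectors to be duplicated are the $\bv_{ij}$ with
$j\in J_i$. We take $t=\bv_{i'i}$ for some $i'\ne i$, and we let $z$ be the sum of
$\by$ and all the remaining summands of $\bx$. The forms $x_i,\dots,x_s$ depend on
disjoint sets of coordinates, so they make up a system. The form $x_i$ involves
every $\bv_{ij}$ with $j\in J_i$, and it does not involve $t$. If $j>i$, then
$j\in J_i$, and the form $x_j$ involves $t$ but not $\bv_{ij}$. Taking
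$F=f(x_i)$, we obtain
\[
  \vert\I_i\vert^{2^{\vert J_i\vert}}
  \le\E\prod_{\alpha\in\{0,1\}^{J_i}}
  f\Bigl(z_i+\sum_{j\in J_i}a_{\theta(i,j)}^{\alpha_j}\Bigr)+o(1).
\]
For each fixed value of $z_i$, the expectation on the right is non-negative. By
Lemma~\ref{base-point}, we may replace $z_i$ by $x$ at the cost of a factor $4$.
This proves \eqref{von-neumann}.
\qed
\end{pf}

\section{Conclusion}

We first prove Theorem~\ref{chain-thm}. Let $\lambda^{(1)},\dots,\lambda^{(R)}$ be
a chain of admissible vectors, with fields $K_r$, and suppose that each of the $R$
inequalities has only finitely many solutions in primes.

Let $r\ge2$. There is at most one index $j$ such that all ratios of the
coordinates of $\lambda^{(r)}$ other than the $j$-th lie in $K_{r-1}$. Indeed,
suppose that there were two such indices, and let $l$ be a third index. Then
every ratio $\lambda_i^{(r)}/\lambda_l^{(r)}$ would lie in $K_{r-1}$, and we would
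have $K_r=K_{r-1}$. We reorder the coordinates of each $\lambda^{(r)}$ so that this
index, if it exists, is $1$.

Now carry out the construction of section~\ref{sect:solution} for each $r$. For
every $i$ and every $j\in J_i$ we have $j\ne1$. Hence the vectors $\theta(i,j)$
attached to $r=1,\dots,R$ form a chain, and Lemma~\ref{bessel} applies to the mean
of $\B_i$ over $r$. Comparing with Lemma~\ref{large-box} and letting $X$ tend to
infinity, we find that
\[
  \frac14\Bigl(\frac{\gamma^s}s\Bigr)^{2^s}\le s\Bigl(\frac CR\Bigr)^{1/E}.
\]
The constants $\gamma$, $C$ and $E$ are effectively computable from $s$ and
$\eps$. So this inequality fails once $R$ exceeds an effectively computable bound,
and Theorem~\ref{chain-thm} follows.

To deduce Theorem~\ref{main-thm}, call an admissible $\lambda$ \emph{exceptional}
if \eqref{ineq} has only finitely many solutions in primes for some $\omega$. If
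there is no exceptional vector, take $K=\Q$. Otherwise, Theorem~\ref{chain-thm}
shows that every chain of exceptional vectors has fewer than $R(s,\eps)$ members.
Take a longest one, and let $K$ be its last field. An exceptional vector with a
ratio outside $K$ would extend this chain, so there is none. This proves
Theorem~\ref{main-thm}.

\begin{thebibliography}{99}

\bibitem{Baker}
A.~Baker, On some diophantine inequalities involving primes,
\emph{J. Reine Angew. Math.} 228 (1967), 166--181.

\bibitem{BH}
R.~C.~Baker and G.~Harman, Diophantine approximation by prime numbers,
\emph{J. London Math. Soc.} (2) 25 (1982), 201--215.

\bibitem{CFZ}
D.~Conlon, J.~Fox and Y.~Zhao, The Green--Tao theorem: an exposition,
\emph{EMS Surv. Math. Sci.} 1 (2014), 249--282.

\bibitem{DH}
H.~Davenport and H.~Heilbronn, On indefinite quadratic forms in five variables,
\emph{J. London Math. Soc.} 21 (1946), 185--193.

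\bibitem{GLZ}
A.~Gambini, A.~Languasco and A.~Zaccagnini, A Diophantine approximation problem
with two primes and one $k$-th power of a prime,
\emph{J. Number Theory} 188 (2018), 210--228.

\bibitem{GS}
B.~Green and M.~Sawhney, Primes of the form $p^2+nq^2$, arXiv:2410.04189.

\bibitem{GT}
B.~Green and T.~Tao, Linear equations in primes,
\emph{Ann. of Math.} (2) 171 (2010), 1753--1850.

\bibitem{Harman}
G.~Harman, Diophantine approximation by prime numbers,
\emph{J. London Math. Soc.} (2) 44 (1991), 218--226.

\bibitem{KKL}
N.~Kravitz, B.~Kuca and J.~Leng, Quantitative concatenation for polynomial box
norms, arXiv:2407.08636.

\bibitem{Liu}
B.~Liu, On a complete written proof of the Generalized Riemann Hypothesis for
Dirichlet $L$-functions, arXiv:2611.38136.

\bibitem{Matomaki}
K.~Matom\"aki, Diophantine approximation by primes,
\emph{Glasgow Math. J.} 52 (2010), 87--106.

\bibitem{MSTT}
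K.~Matom\"aki, X.~Shao, T.~Tao and J.~Ter\"av\"ainen, Higher uniformity of
arithmetic functions in short intervals I. All intervals,
\emph{Forum Math. Pi} 11 (2023), e29.

\bibitem{Ramachandra}
K.~Ramachandra, Two remarks in prime number theory,
\emph{Bull. Soc. Math. France} 105 (1977), 433--437.

\bibitem{Schmidt}
W.~M.~Schmidt, \emph{Diophantine Approximation},
Lecture Notes in Mathematics 785, Springer, 1980.

\bibitem{TZ1}
T.~Tao and T.~Ziegler, Concatenation theorems for anti-Gowers-uniform functions
and Host--Kra characteristic factors, \emph{Discrete Anal.} 2016, Paper No.~13.

\bibitem{TZ2}
T.~Tao and T.~Ziegler, Polynomial patterns in the primes,
\emph{Forum Math. Pi} 6 (2018), e1.

\bibitem{Vaughan}
R.~C.~Vaughan, Diophantine approximation by prime numbers, I,
\emph{Proc. London Math. Soc.} (3) 28 (1974), 373--384.

\bibitem{Walker}
A.~Walker, Linear inequalities in primes,
\emph{J. Anal. Math.} 145 (2021), 29--127.

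\end{thebibliography}

\end{document}
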